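\documentclass[aps,prl,onecolumn,amsmath,amssymb]{revtex4-1}
\usepackage{amsthm,braket}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lema}{Lemma}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\Hh}{\mathsf H}
\newcommand{\Cc}{\mathsf C}
\newcommand{\T}{\mathbb T}
\newcommand{\D}{\mathcal D}
\newcommand{\st}{{\rm st}}
\newcommand{\e}{\mathbf e}
\renewcommand{\d}{{\rm d}}

\begin{document}

\title{Width of the fractal peaks of the spin Drude weight in a periodically driven $XXZ$ chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how the fractal spin Drude weight of the Trotterized $XXZ$ chain forms in time. At infinite temperature and time $t$, the peak around each commensurate anisotropy has a width between $c\,t^{-1/2}$ and $C\,t^{-1/2}\ln^2t$. This follows from two theorems. At a commensurate point, the finite-time Drude weight converges to the Mazur bound at the diffusive rate $1/t$, up to logarithms and with explicit dependence on the denominator. At a detuning $\delta$ from such a point, the commensurate weight survives at all times $t\ll\delta^{-2}$. The proofs use neither the Bethe ansatz nor hydrodynamics.
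\end{abstract}
\maketitle

{\bf Introduction.--}
Spin transport in the easy-plane $XXZ$ chain is ballistic because the current overlaps with quasi-local conservation laws \cite{prosen11,pi13,prosen14,pereira14}. The resulting Mazur bound \cite{mazur} on the Drude weight jumps at every commensurate anisotropy $\eta=\pi l/m$. Bethe ansatz and generalized hydrodynamics predict that the bound is exact \cite{ilievski17,urichuk19}. At any finite time, however, the current autocorrelation function is smooth in $\eta$. Each jump must therefore grow out of a peak that narrows with time.

Ljubotina, Zadnik and Prosen \cite{lzp} extended the conservation laws to the integrable Trotterization of the chain. They evaluated the Mazur bound from a conjectured kernel, numerically for general $m$. Their simulations suggested that the bound is attained, that convergence slows down with $m$, and that the peak at $\eta=\pi/2$ narrows as $t^{-1/2}$.

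The theory of these finite-time effects has been hydrodynamic. For the Hamiltonian chain it predicts a finite regular d.c.\ conductivity at commensurate points \cite{agrawal20,ae23}. Along Fibonacci fractions it gives a crossover time $m^4$, which is the inverse square of the detuning $\delta$, while the locality argument of Ref.~\cite{agrawal20} reaches only $1/|\delta|$. Hydrodynamics of the circuit was developed in Ref.~\cite{hubner24}. Recent microscopic proofs establish the leading transport exponents of the Hamiltonian chain and the crossover near isotropy (see \cite{takasan26} and references therein), but those bounds do not resolve the peaks. Related jumps in the boundary-driven chain are studied in Ref.~\cite{narula26}.

Here we prove the exponent $1/2$ for every peak of the circuit. The main step is an upper bound on the low-frequency spectral weight of the current, with controlled dependence on $m$. Full proofs are given in the Supplementary material (SM).

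{\bf The model.--}
The propagator is $\U=\U_{odd}\,\U_{even}$, where $\U_{even}=\prod_nU_{2n-1,2n}$ and $\U_{odd}=\prod_nU_{2n,2n+1}$. The gate $U$ fixes $\ket{\uparrow\uparrow}$ and $\ket{\downarrow\downarrow}$, and acts on $\ket{\uparrow\downarrow},\ket{\downarrow\uparrow}$ as
\begin{equation}
\frac1{\sin(\lambda+\eta)}\begin{pmatrix}\sin\eta&\sin\lambda\\ \sin\lambda&\sin\eta\end{pmatrix},
\qquad 0<\eta<\pi,\quad\lambda=i\xi .
\end{equation}
We fix $\xi>0$ and vary $\eta$, as in Ref.~\cite{lzp}.

{\bf Spin currents.--}
Let $S$ shift operators one site to the right. The local currents are $j_{2n}=\U_{even}^\dagger\sigma^z_{2n}\U_{even}-\sigma^z_{2n}$ and $j'_{2n+1}=\U_{even}^\dagger S(j_{2n})\,\U_{even}$, and $J=\sum_n(j_{2n}+j'_{2n+1})$. We study the Kubo formula before its long-time limit is taken,
\begin{equation}
D_t(\eta)=\lim_{N\to\infty}\frac1{2Nt}\sum_{\tau=1}^t2^{-N}{\rm tr}\,[J\,\U^{-\tau}J\,\U^\tau].
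\end{equation}
This {\em finite-time Drude weight} is real and continuous in $\eta$.

{\bf Convergence to the Mazur bound.--}
Let $0<l<m$ be coprime, and define
\begin{equation}
D^{(m)}=2\left[1-\frac{\sin(\pi/m)}{\pi/m}\;
\frac{\arccos\big(\cos(\pi/m)/\cosh\xi\big)}{\sqrt{\cosh^2\xi-\cos^2(\pi/m)}}\right].
\label{Dm}
\end{equation}
For $m=2$ this is $2(1-{\rm sech}\,\xi)$. As $m\to\infty$ it tends to the envelope $D^{(\infty)}=2(1-{\rm Gd}\,\xi/\sinh\xi)$, where ${\rm Gd}$ is the Gudermannian. These are the two cases evaluated analytically in Ref.~\cite{lzp}. Let $y$ be the least positive integer with $yl\equiv\pm1\pmod m$, and put $\Lambda=y^2m^2$.

\begin{thm}\label{t1}
The optimized Mazur bound of Ref.~\cite{lzp} equals $D^{(m)}$. There is a constant $C$, depending only on $\xi$, such that for all $l/m$ and all $t\ge2$,
\begin{equation}
|D_t(\pi l/m)-D^{(m)}|\le C\,\Lambda\,\frac{\ln^4t}{t}.
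\label{rate}
\end{equation}
\end{thm}

{\bf Width of the peaks.--}
Fix $\eta_0=\pi l/m$. The next result holds for arbitrary real anisotropies near $\eta_0$.

\begin{thm}\label{t2}
If $t\to\infty$ and $t(\eta_t-\eta_0)^2\to0$, then $D_t(\eta_t)\to D^{(m)}$.
\end{thm}

The height $D^{(m)}-D^{(\infty)}$ of the peak is strictly positive (Appendix F). Fix $0<f<1$, and let $(\eta_0-w_t^-,\eta_0+w_t^+)$ be the largest interval around $\eta_0$ on which
\[
D_t(\eta)>D^{(\infty)}+f\,(D^{(m)}-D^{(\infty)}).
\]
For $f=1/2$ its length is the full width at half maximum.

\begin{thm}\label{t3}
There are $c,C>0$, depending on $\xi$, $\eta_0$ and $f$, such that for all large $t$
\begin{equation}
c\,t^{-1/2}\le w_t^\pm\le C\,t^{-1/2}\ln^2t .
\end{equation}
\end{thm}

\begin{proof}
A failure of the lower bound would give a sequence contradicting Theorem \ref{t2}. For the upper bound, consider the fractions $l'/m'$ with $l'm-lm'=\pm1$. For either sign, the allowed $m'$ form an arithmetic progression of step $m$. The anisotropy $\eta'=\pi l'/m'$ satisfies $\eta'-\eta_0=\pm\pi/(mm')$, and its parameter $y$ is at most $m$. Theorem \ref{t1} gives
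\begin{equation}
|D_t(\eta')-D^{(m')}|\le\frac{C\pi^2\ln^4t}{t\,(\eta'-\eta_0)^2}.
\end{equation}
Take $m'\sim c_1\sqrt t/\ln^2t$ with $c_1$ small. Since $D^{(m')}\to D^{(\infty)}$, the value $D_t(\eta')$ is eventually below the threshold.
\end{proof}

Along these fractions, Theorem \ref{t2} shows that $D_t(\eta')$ is still far from its limit when $1\ll t\ll m'^2$. Hence the factor $m^2$ in \eqref{rate} is optimal up to logarithms.

{\bf Quasilocal integrals of motion.--}
We outline the proofs. At $\eta=\pi l/m$ the conservation laws $Z(z)$ of Ref.~\cite{lzp} are quasi-local in the strip $z=u+ib$, $|b|<\pi/2m$. Their Hermitian part $B=Z+Z^\dagger$ is the logarithmic $b$-derivative of a {\em unitary} monodromy matrix. The auxiliary representations on the two edges of the strip are equivalent. Consequently, a suitable derivative of $B$, integrated across the strip, has almost no overlap with the time-averaged current. A further integration over $u$ expresses the slow part of the current through $Z$. All error terms are norms that can be computed from one tridiagonal matrix.

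For Theorem \ref{t2} we view $Z$ as a sum over walks on auxiliary levels $p=1,2,\dots$. A walk leaves level $p$ at a rate proportional to $\sin^2p\eta$. At $\eta_0+\delta$ it is therefore trapped at level $m$ for about $\delta^{-2}$ sites. Damping these long walks gives almost conserved operators close to the commensurate $Z$.

{\bf Discussion.--}
We have proven the exponent of the peak width observed in Ref.~\cite{lzp}, for all commensurate anisotropies, together with a rate of convergence to the fractal limit.

The results have four limitations. We do not know whether the logarithms are needed. The factor $y^2$ is probably not optimal, since hydrodynamics suggests $m^2$ in place of $\Lambda\sim m^4$ for Fibonacci fractions \cite{agrawal20}. Our upper bound applies at commensurate points, which is enough to bound the width but does not give the line shape or the decay law at irrational $\eta/\pi$. Finally, our constants are not uniform in the continuous-time limit $\xi\to0$.

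\clearpage
\setcounter{equation}{0}
\renewcommand{\theequation}{S-\arabic{equation}}
\begin{center}{\bf Supplementary material}\end{center}

In Appendices A--F we take $\eta=\pi l/m$. Constants implied by $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $\xi$, unless stated otherwise.

\section{Appendix A: Spectral form of the Kubo formula}

In this appendix we reduce \eqref{rate} to a spectral estimate. We work in the Hilbert space of extensive observables \cite{doyon17}. It is the completion of the sums $\sum_nS^{2n}(a)$, with $a$ local and traceless, in the inner product
\[
\langle A,A'\rangle=\lim_{N\to\infty}\frac2N\,2^{-N}{\rm tr}\,A^\dagger A'.
\]
Finite strings of letters $1,\sigma^z,\sigma^\pm$, modulo even translations, form an orthogonal basis. The half-step evolution $\V A=\U_{even}^\dagger S(A)\,\U_{even}$ is unitary, and $\V^2A=\U^\dagger A\,\U$. Let $\Pi$ project on its fixed vectors.

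Put $\epsilon_n=+1$ for odd $n$ and $-1$ for even $n$. A subscript $\pm$ refers to sites with $\epsilon_n=\pm1$. Let $M=\sum\sigma^z_n$ and $M_\st=\sum\epsilon_n\sigma^z_n$. The definition of the currents gives
\begin{equation}
J_0:=\sum_nj_{2n}=\tfrac12(1+\V)M_\st,\qquad J=(1+\V)J_0 .
\end{equation}
Let $\mu$ be the spectral measure of $\V=e^{i\omega}$ in the vector $J_0$. Its mass is at most $2$, and
\begin{equation}
D_t=\int_{-\pi}^\pi\mu(\d\omega)\,\cos^2\frac\omega2\;\frac1t\sum_{\tau=1}^te^{2i\omega\tau}.
\end{equation}
The integrand is bounded in modulus by $\min(1,1/t|\omega|)$. We will prove:

\begin{prop}\label{p1}
$\mu(\{0\})=D^{(m)}$, and $\mu(\{1/t\le|\omega|\le2/t\})\lesssim\Lambda\ln^3t/t$ for all integers $t\ge2$.
\end{prop}

Summing over dyadic bands then gives \eqref{rate}:
\[
|D_t-D^{(m)}|\lesssim\frac1t+\Lambda\sum_{k\ge1}\min\Big(1,\frac{2^k}t\Big)\frac{k^3}{2^k}\lesssim\Lambda\frac{\ln^4t}t .
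\]

\section{Appendix B: Unitary Lax operator and the integrals of motion}

Here we generate the conservation laws from a unitary Lax operator. Representations of this kind at roots of unity go back at least to Ref.~\cite{bgs93}. Let $b_0=\pi/2m$, $|b|\le b_0$, $x\in\mathbb R$ and $\zeta=x+ib$. For $0\le k\le m$ set
\begin{equation}
s_k=\sin k\eta,\quad\theta_k=k\eta-b,\quad a_k=\cos(\theta_k+ix),\quad
c_k^2=\sin^2\theta_k-\sin^2b=s_k\sin(\theta_k-b).
\end{equation}
The distance from $\theta_k$ to $\pi\mathbb Z$ is at least $|b|$, so we may take $c_k\ge0$. Also $c_0=c_m=0$. The auxiliary space has basis $\ket0,\dots,\ket{m-1}$. On the pair $\ket{\uparrow,k},\ket{\downarrow,k-1}$ define
\begin{equation}
L(x,b)=\frac1{|\cosh\zeta|}\begin{pmatrix}a_k&ic_k\\ic_k&\bar a_k\end{pmatrix}.
\label{lax}
\end{equation}
The blocks $k=0,m$ are one-dimensional. Since $|a_k|^2+c_k^2=|\cosh\zeta|^2$, the operator $L$ is unitary.

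For $|b|<b_0$, $L$ is the complex-spin Lax operator of Ref.~\cite{lzp} at $\varphi=(\pi+\eta)/2-ix$ and $2\eta s=2b-\eta$, up to a scalar and an $x$-independent diagonal change of auxiliary basis. The Yang--Baxter equation therefore reads
\begin{equation}
U_{12}\,L_1(x,b)L_2(x+\xi,b)=L_1(x+\xi,b)L_2(x,b)\,U_{12}.
\label{rll}
\end{equation}

Let $w=\sum_{k=1}^{m-1}w_k\ket{k-1}\bra k$ with $w_k=s_k/c_k=c_k/\sin(\theta_k-b)$. We claim that
\begin{align}
-iL^\dagger\partial_bL&=\tfrac12\tanh\zeta\,\sigma^z-\frac{\sigma^-w}{\cosh\zeta}+{\rm h.c.},\label{db}\\
L^\dagger w^pL&=(\cos p\eta-is_p\tanh\zeta\,\sigma^z)\,w^p+\frac{is_p}{\cosh\zeta}\,(\sigma^+w^{p-1}+\sigma^-w^{p+1}).\label{ric}
\end{align}
Equation \eqref{db} follows from ${\rm Im}(\bar a_k\partial_ba_k)=\frac12\sinh2x$ and $a_k\partial_bc_k-c_k\partial_ba_k=-w_k\cosh\bar\zeta$. For \eqref{ric}, the entries of $|\cosh\zeta|^2L^\dagger wL$ are, with $w_0=w_m=0$,
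\begin{align*}
\uparrow\uparrow:\quad&a_k\bar a_{k-1}w_k+c_kc_{k-1}w_{k-1}=w_k\cosh(\zeta-i\eta)\cosh\bar\zeta,\\
\downarrow\downarrow:\quad&c_kc_{k-1}w_k+\bar a_ka_{k-1}w_{k-1}=w_{k-1}\cosh(\zeta+i\eta)\cosh\bar\zeta,\\
\uparrow\downarrow:\quad&i(s_k\bar a_{k-1}-\bar a_ks_{k-1})=i\sin\eta\cosh\bar\zeta,\\
\downarrow\uparrow:\quad&i(c_ka_{k-1}w_{k-1}-a_kc_{k-1}w_k)=iw_kw_{k-1}\sin\eta\cosh\bar\zeta .
\end{align*}
Thus $L^\dagger wL=w\cos\eta+i\hat w\sin\eta$, where $\hat w=(\sigma^++\sigma^-w^2-\sinh\zeta\,\sigma^zw)/\cosh\zeta$. The operator $\hat w$ commutes with $w$, and $\hat w^2=w^2$. Taking powers gives \eqref{ric}.

Now let $z=u+ib$, and give site $n$ the parameter $\zeta_n=x_n+ib=z-\epsilon_n\xi/2$. Iterating \eqref{ric} suggests the definition
\begin{equation}
W_n^p=(\cos p\eta-is_p\tanh\zeta_n\,\sigma_n^z)W_{n+1}^p+\frac{is_p}{\cosh\zeta_n}\big(\sigma_n^+W_{n+1}^{p-1}+\sigma_n^-W_{n+1}^{p+1}\big),\qquad W_n^0=1 .
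\label{W}
\end{equation}
Precisely, $W^p_n$ is the sum of the strings generated by \eqref{W} in which the {\em level} $p$ eventually reaches $0$. Since $s_m=0$, only levels below $m$ occur. We abbreviate \eqref{W} as $W_n=\mathbf L_nW_{n+1}$, and set
\begin{equation}
Z_n=\tfrac12\tanh\zeta_n\,\sigma_n^z-\frac{\sigma_n^-W_{n+1}^1}{\cosh\zeta_n},\quad B_n=Z_n+Z_n^\dagger,\quad Z=\sum_nZ_n,\quad B=\sum_nB_n .
\label{Z}
\end{equation}
Comparing coefficients shows that $Z(z)$ is $-i\sin\eta$ times the charge of Ref.~\cite{lzp} at $\varphi=\pi/2-iz$.

Appendix C shows that unfinished strings have exponentially small norm. By \eqref{db} and \eqref{ric}, $B_n$ is therefore the limit of $(L_{n+1}\cdots L_N)^\dagger(-iL_n^\dagger\partial_bL_n)(L_{n+1}\cdots L_N)$ as $N\to\infty$. Equation \eqref{rll} then gives
\begin{equation}
\V(B_{2k}+B_{2k+1})=B_{2k+1}+B_{2k+2},
\label{closed}
\end{equation}
so $\V B=B$. It follows that $(\V-1)Z(z)$ is both holomorphic and antiholomorphic. It vanishes as $u\to\infty$, where $Z\to M/2$. Hence $\V Z=Z$.

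We need two consequences. Let $M_1=\sum n\sigma_n^z$. Conservation of spin by each gate gives $\V M_1-M_1=J_0-M$. Since $[M,Z]=0$, we have, coefficient by coefficient,
\begin{equation}
[J_0,Z]=(\V-1)[M_1,Z].
\label{twist}
\end{equation}

The second uses derivatives with respect to individual inhomogeneities, as in Ref.~\cite{pozsgay20}. Write $\partial_n=\partial/\partial x_n$, let $\partial_\pm$ be its sum over sites of type $\pm$, and put $\partial_\st=\partial_+-\partial_-$. Equation \eqref{closed} persists when the two parameters entering any gate are shifted equally. So $\V$ maps the sum of $\partial_{n'}B_n$ over $n\in\{2k,2k+1\}$, $n'\in\{2k',2k'+1\}$ to the sum with all indices increased by one. Multiply by $2(k'-k)$. In the first sum this factor equals $n'-n-(\epsilon_{n'}-\epsilon_n)/2$, and in the second it equals $n'-n+(\epsilon_{n'}-\epsilon_n)/2$. Summing over $k,k'$ gives
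\begin{equation}
\tfrac12(1+\V)(\partial_\st B-\partial_uB_\st)=(\V-1)(A+A^\dagger),\qquad
B_\st=\sum_n\epsilon_nB_n,\quad A=\sum_{n,n'}(n'-n)\,\partial_{n'}Z_n .
\label{gauge}
\end{equation}

\section{Appendix C: Quasi-locality and inner products}

This appendix collects properties of the tridiagonal transfer matrix used in Refs.~\cite{prosen14,lzp}. Vectors are indexed by $p=1,\dots,m-1$, and $f\cdot g=\sum f_pg_p$. We write $s^2={\rm diag}(s_p^2)$, $\e=(1,0,\dots,0)$ and $(\Cc f)_p=\frac12(f_{p-1}+f_{p+1})$, with $f_0=f_m=0$. Put
\[
d_p=\sin(\pi p/m),\qquad|f|_*=\max_p|f_p|/d_p .
\]
Then $\Cc d=\cos(\pi/m)\,d$. The arithmetic of $l/m$ enters the estimates only through
\begin{equation}
d_p=|\sin yp\eta|\le y\,|s_p|.
\label{arith}
\end{equation}

Take two sets of parameters $\zeta_\pm$ and $\zeta'_\pm$. Put $\Delta_n=\zeta_n-\bar\zeta_n'$ and $\kappa_n=1/(\cosh\zeta_n\cosh\bar\zeta'_n)$. Let $F_n=(W_n',W_n)$ denote the vector of normalized traces of $W_n'^{\,p\dagger}W_n^p$. Using $\tanh\zeta\tanh\bar\zeta'=1-\kappa\cosh\Delta$, Eq.~\eqref{W} gives
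\begin{equation}
F_n=F_{n+1}-\kappa_ns^2\big[(\cosh\Delta_n-\Cc)F_{n+1}-\e/2\big].
\label{rec}
\end{equation}
For $\Delta_\pm=\Delta=z-\bar z'$, set $\gamma=\cosh\Delta$, $\Hh=\gamma-\Cc$ and $\T_n=1-\kappa_ns^2\Hh$. The solution does not depend on $n$:
\begin{equation}
F=\tfrac12\Hh^{-1}\e,\qquad F_p=\frac{\sinh(m-p)\Delta}{\sinh m\Delta}.
\label{F}
\end{equation}
From now on a numerical subscript on $F$ is a level. The off-diagonal strings contribute $\frac12(\kappa_++\kappa_-)F_1$ to $\langle Z(z'),Z(z)\rangle$. This is the kernel conjectured in Ref.~\cite{lzp}.

We need estimates in two cases:
\[
\text{(I)}\ \ z=z',\ \Delta=2ib;\qquad\qquad\text{(II)}\ \ z=u,\ z'=u'\ \text{real},\ |\Delta|\le1 .
\]
In both, $\kappa_\pm\asymp\kappa:=e^{-2|u|}$. In case (I) the matrices $\T_\pm$ have nonnegative entries, and $\T_\pm d\le(1-a)d$ with
\begin{equation}
a=\min\kappa_\pm\;\sin^2(\pi/m)\,[\cos2b-\cos(\pi/m)]>0.
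\label{gap}
\end{equation}
The strings unfinished after $r$ sites thus have squared norm at most $m(1-a)^r$. Exponential decay persists under small complex changes of the $\zeta_n$. This justifies the series above, their derivatives, and the insertion of weights polynomial in the length.

Consider a $2$-periodic recursion $G_n=\T_nG_{n+1}+I_n$. Let $\chi=\kappa_+\kappa_-/(\kappa_++\kappa_-)$. From $1-\T_+\T_-=(\kappa_++\kappa_-)s^2\Hh(1-\chi s^2\Hh)$ we obtain its unique solution,
\begin{equation}
(\kappa_++\kappa_-)G_\pm=\Hh^{-1}s^{-2}(I_++I_-)+(1-\chi s^2\Hh)^{-1}\big[\chi(I_++I_-)-\kappa_\pm I_\mp\big].
\label{sol}
\end{equation}
Pairing the recursion with $s^{-2}F$ and summing over a period gives
\begin{equation}
\sum_\pm\tfrac12\kappa_\pm\,\e\cdot G_\mp=s^{-2}F\cdot(I_++I_-).
\label{flux}
\end{equation}

In both cases $1/\chi=\gamma+\cosh\xi\cosh(u+u')$. Dividing $1-\chi s^2\Hh$ by its diagonal leaves an off-diagonal part of $|\cdot|_*$-norm at most $\chi/(1-\chi\gamma)\le{\rm sech}\,\xi$. Hence $(1-\chi s^2\Hh)^{-1}$ is $O(1)$ in that norm. Also $1-\chi(\gamma+1)\gtrsim1$, so $(1-\chi s^2\Hh)^{-1}s^2=s(1-\chi s\Hh s)^{-1}s$ is $O(1)$ on $\ell^2$.

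\section{Appendix D: Three norm estimates}

Here we bound the operators that will appear as error terms. Let $K=1/[m(b_0-|b|)]$.

\begin{lema}\label{l1}
(a) For real $|\alpha_\pm|\le2$, put $\alpha_0=(\alpha_+\kappa_++\alpha_-\kappa_-)/(\kappa_++\kappa_-)$ with $\kappa_\pm=|\cosh\zeta_\pm|^{-2}$. Then
\[
\|(\alpha_+\partial_++\alpha_-\partial_-)Z\|^2\lesssim\kappa\,mK^2(1+\alpha_0^2K).
\]
(b) For each $z$ there is a scalar $c$ such that $\|\frac12[M_1,Z]+c\,\partial_zZ\|^2\lesssim\Lambda^2mK^2/\kappa$.

\noindent(c) At $b=0$, $\ \|\int_{-R}^RA(u)\,\d u\|\lesssim e^R\Lambda\ln^{3/2}m$.
\end{lema}

\begin{proof}
In case (I), Eq.~\eqref{F} gives $0\le F_p\lesssim K(m-p)/m$. The lowest eigenvalue of $\Hh$ is $\cos2b-\cos(\pi/m)\asymp1/(m^2K)$, with eigenvector $d$. Hence
\begin{equation}
\|F\|_2^2\lesssim mK^2,\quad|F|_*+|pF|_*\lesssim mK,\quad d\cdot F\asymp mK,\quad F\cdot\Hh^{-1}F\lesssim m^3K^3 .
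\label{Fb}
\end{equation}

(a) The $\sigma^z$ terms contribute $O(\kappa^2)$. For the rest, shift $\zeta_\pm$ by $\alpha_\pm h$ and $\bar\zeta'_\pm$ by $\alpha_\pm h'$. We need $\partial_h\partial_{h'}$ at zero of $\mathcal K=\sum_\pm\frac12\kappa_\pm\e\cdot F_\mp$. Define
\[
\gamma=\frac{\kappa_+\cosh\Delta_++\kappa_-\cosh\Delta_-}{\kappa_++\kappa_-},\qquad g=\chi(\cosh\Delta_+-\cosh\Delta_-),
\]
and form $\Hh$, $\T_\pm$ and $F$ with this $\gamma$. By \eqref{rec}, $G_\pm=F_\pm-F$ obeys the periodic recursion with $I_\pm=\mp gs^2F_\mp$. Equation \eqref{sol} gives $F_+-F_-=-g(1-\chi s^2\Hh)^{-1}s^2F$ to first order in $g$. By \eqref{flux}, up to terms cubic in $g$,
\[
\mathcal K=\tfrac12(\kappa_++\kappa_-)F_1-g^2F\cdot(1-\chi s^2\Hh)^{-1}s^2F .
\]
At $h=h'=0$, $g$ vanishes and its first derivatives are $O(\kappa)$. Derivatives of $\kappa_\pm$ are $O(\kappa)$. The first derivatives of $\gamma$ have modulus $|\alpha_0\sin2b|\lesssim|\alpha_0|/m$, and its mixed derivative is $O(1)$. Finally, $\partial_\gamma F_1=-2F\cdot F$ and $\partial_\gamma^2F_1=4F\cdot\Hh^{-1}F$. The claim follows from \eqref{Fb}.

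(b) On the strings of $Z$, the map $\frac12[M_1,\cdot]$ is multiplication by the sum $\mathcal A$ of the levels on all bonds. Put $Y_n=(\mathcal A+c\,\partial_z)W_n$, counting bonds from $(n-1,n)$ onwards. Then
\[
Y_n=pW_n+c\,(\partial_z\mathbf L_n)W_{n+1}+\mathbf L_nY_{n+1}.
\]
Differentiating \eqref{rec} shows that $G_n=(W_n,Y_n)$ obeys the periodic recursion with $I_n=pF-c\,\kappa_n\sinh\Delta\,s^2F$. Let $\rho=s^{-2}(I_++I_-)$.

If $|b|\le b_0/2$, take $c=0$. Otherwise choose $c$ so that $d\cdot\rho=0$. Equations \eqref{arith} and \eqref{Fb} give
\[
|c\,\kappa\sinh\Delta|\lesssim y^2m,\qquad|c|\kappa\lesssim\Lambda,\qquad d_p|\rho_p|\lesssim y^2mK,\qquad|I_\pm|_*\lesssim\Lambda K .
\]
Comparing eigenvalues, $\Hh\ge\frac12(1-\Cc)$ on $d^\perp$, and on the whole space if $|b|\le b_0/2$. Apply Hardy's inequality, $\sum f_p^2/p^2\le4\sum(f_p-f_{p-1})^2$, from both ends to the real vector $f=\Hh^{-1}\rho$. This gives
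\[
\|f/d\|_2^2\lesssim m^2f\cdot\Hh f=m^2\rho\cdot f\lesssim m^2\,y^2m^{3/2}K\,\|f/d\|_2 .
\]
The second term in \eqref{sol} has $|\cdot|_*$-norm $O(\Lambda K)$. Therefore
\begin{equation}
\|G_\pm/d\|_2\lesssim\Lambda m^{3/2}K/\kappa .
\label{Gb}
\end{equation}

Expanding the norm of $Y_n-pW_n$ shows that $(Y_n,Y_n)$ obeys the periodic recursion with source
\[
2p\,{\rm Re}\,G_n-p^2F+O(|c|^2\kappa s^2F)+2\,{\rm Re}\big[\bar c\,\kappa_ns^2(\tanh\bar\zeta_n\,\Hh+\sinh\Delta)G_{n+1}\big].
\]
The last two terms come from $\partial_\zeta\partial_{\bar\zeta'}$ and $\partial_{\bar\zeta'}$ of the coefficients in \eqref{rec}. Insert this source in \eqref{flux}, drop the negative term, and use $F\cdot\Hh G=\frac12\e\cdot G$. The result is at most a constant times
\[
\sum_\pm\Big[y^2m^{3/2}K\|G_\pm/d\|_2+|c|^2\kappa\|F\|_2^2+|c|\kappa\Big(|\e\cdot G_\pm|+\frac{\|F\|_2\|G_\pm\|_2}m\Big)\Big]\lesssim\frac{\Lambda^2mK^2}\kappa .
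\]
The derivatives of the prefactors in \eqref{Z} add only $O(|c|^2\kappa K)$.

(c) We use case (II), and put $\ell=1/(|\Delta|+1/m)$. The entries of $\Hh^{-1}$ are nonnegative, and $(\Hh^{-1})_{pq}\le((1-\Cc)^{-1})_{pq}\le2\min(p,m-p)\le md_p$. Also $\Hh^{-1}d=d/(\cosh\Delta-\cos\frac\pi m)$. With \eqref{arith} and $\sum1/d_p\lesssim m\ln m$, this gives
\begin{equation}
|\Hh^{-1}f|_*\le m\|f\|_1,\qquad|\sinh\Delta\,\Hh^{-1}f|_*\lesssim\ell|f|_*,\qquad\|s^{-2}f\|_1\lesssim\frac{\Lambda\ln m}m|f|_* .
\label{three}
\end{equation}
Since $0\le F_p\le e^{-p|\Delta|}$, we have $\|F\|_1\lesssim\ell$. The $\Delta$-derivatives are $\dot F=-\sinh\Delta\,\Hh^{-1}F$ and $\ddot F=-\gamma\Hh^{-1}F-2\sinh\Delta\,\Hh^{-1}\dot F$. Thus $|\dot F|_*\lesssim m$ and $|\ddot F|_*\lesssim m\ell$.

Now let $Y_n=\sum_{n'\ge n}(n'-n+1)\partial_{n'}W_n$. Then $Y_n=\partial_uW_n+\mathbf L_nY_{n+1}$ and $A=-\sum\sigma_n^-Y^1_{n+1}/\cosh x_n$. The vector $G_n=(W_n(u'),Y_n(u))$ has source $\dot F$. Equations \eqref{sol} and \eqref{three}, and their $u'$-derivative, give
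\[
|G_\pm|_*\lesssim m\Lambda\ln m/\kappa,\qquad|\partial_{u'}G_\pm|_*\lesssim\ell\,m\Lambda\ln m/\kappa .
\]
The source for $(Y_n(u'),Y_n(u))$ is the sum of $\ddot F$, of $\partial_{u'}G_n$, and of the latter with $u,u'$ exchanged. By \eqref{flux} and \eqref{three},
\[
|\langle A(u'),A(u)\rangle|\lesssim\ell\,\Lambda^2\ln^2m/\kappa .
\]
The integral of $\ell$ over $u,u'$ in a unit interval is $O(\ln m)$. Split $[-R,R]$ into such intervals and sum the norms.
\end{proof}

\section{Appendix E: Crossing the strip}

In this appendix we use the equivalence of the two edges $b=\pm b_0$. Conjugation of the current by unitary monodromy matrices, and a relation analogous to \eqref{twist}, also appear in Ref.~\cite{takasan26}. The connection between the edges of the strip and the spin-carrying quasiparticles is known from the Bethe ansatz \cite{deluca17,ilievski17}.

Assume $t\ge\Lambda$, and let $\phi$ be one of the filters
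\[
\phi_0(\omega)=\Big|\frac1t\sum_{\tau=1}^te^{i\tau\omega}\Big|^2,\qquad\phi_1(\omega)=|1-e^{it\omega}|^2\phi_0(\omega).
\]
Both satisfy $\phi\lesssim\min(1,1/t^2\omega^2)$. We regard them as Laurent polynomials in $\V$ and define
\[
X=\tfrac12(1+\V)^\dagger\phi\,J_0 .
\]
This operator is Hermitian. Its density has range $O(t)$ and operator norm $O(1)$. Since $\V Z=Z$, commutation with $Z$ commutes with $\V$. Equation \eqref{twist}, the conservation of $\partial_zZ$ and Lemma \ref{l1}(b) therefore give
\begin{equation}
\|[B,X]\|\lesssim\frac{\Lambda K}t\sqrt{\frac m\kappa}.
\label{comm}
\end{equation}

Put $b_1=b_0(1-t^{-14})$, $\kappa_\pm=|\cosh\zeta_\pm|^{-2}$, and
\[
v(u,b)=\frac{\kappa_+-\kappa_-}{\kappa_++\kappa_-},\qquad\D=\partial_\st-v(u,b_1)\,\partial_u .
\]

\begin{lema}\label{l2}
For $|u|\le\frac12\ln t$, $\displaystyle\quad\Big|\frac1{2b_1}\int_{-b_1}^{b_1}\langle X,\D B(u+ib)\rangle\,\d b\Big|\lesssim\Lambda\frac{\ln^2t}t$.
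\end{lema}

\begin{proof}
Work on $N$ sites together with the auxiliary space, using $2/N$ times the normalized trace as inner product. We let $N\to\infty$ first, so operators whose normalized Hilbert--Schmidt norm is bounded in $N$ are negligible. Set
\[
T_b=L_1\cdots L_N,\qquad B^N=-iT_b^\dagger\partial_bT_b,\qquad\Gamma_b=-i(\D T_b)T_b^\dagger,\qquad X_b=T_bXT_b^\dagger .
\]
By \eqref{db} and \eqref{ric}, $B^N$ differs from the truncation of $B$ only by strings unfinished at site $N$. By \eqref{gap} these are negligible, also after applying $\D$ or $[\,\cdot\,,X]$, uniformly for $|b|\le b_1$.

Direct differentiation gives $\partial_b\Gamma_b=T_b(\D B^N)T_b^\dagger$ and $\partial_bX_b=iT_b[B^N,X]T_b^\dagger$. Hence
\begin{equation}
\int_{-b_1}^{b_1}\langle X,\D B^N\rangle\,\d b=\langle X_0,\Gamma_{b_1}-\Gamma_{-b_1}\rangle+\int_{-b_1}^{b_1}\langle X_b-X_0,\partial_b\Gamma_b\rangle\,\d b .
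\label{green}
\end{equation}

{\em The integral on the right.} In Lemma \ref{l1}(a), the derivative $\D$ has $\alpha_0=v(u,b)-v(u,b_1)=O(b_0-|b|)$. So $\|\partial_b\Gamma_b\|\lesssim K\sqrt{\kappa m}$. We bound $\|X_b-X_0\|$ by integrating \eqref{comm}. Since $\int_0^{b_1}K\,\d b=14\ln t/m$, the integral is $O(\Lambda\ln^2t/mt)$, as required.

It remains to show that the boundary term is $O(t^{-3})$. This suffices because $1/b_1\lesssim m\le\sqrt t$.

{\em A local form of $\Gamma_{\pm b_1}$.} We have $\Gamma=\sum_n(L_1\cdots L_{n-1})h_n(L_1\cdots L_{n-1})^\dagger$, where $h_n=-i(\epsilon_n-v)(\partial_nL_n)L_n^\dagger$. At $b=\pm b_1$ we have $(\epsilon_n-v)\kappa_n=2\epsilon_n\chi$. By \eqref{lax}, the normalized trace of $h_n$ over site $n$ is then $\epsilon_nq$, where
\[
q={\rm diag}\big[\tfrac12\chi(\sin2\theta_{k+1}-\sin2\theta_k)\big].
\]
For diagonal $f$, the same partial trace of $L_nfL_n^\dagger$ is $f-\kappa_n\mathcal Lf$, where
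\[
(\mathcal Lf)_k=\tfrac12c_k^2(f_k-f_{k-1})+\tfrac12c_{k+1}^2(f_k-f_{k+1}).
\]
In the maximum norm $\|\mathcal L\|\le2\cos^2b$, while
\[
\chi^{-1}-2\cos^2b=\sinh^2x_++\sinh^2x_-\gtrsim1/\kappa .
\]
So we can solve $(\chi^{-1}-\mathcal L)f=q$, and $f^{(n)}=-\epsilon_nf/\kappa_n$ is $O(1)$. Replace $h_n$ by
\[
\tilde h_n=h_n+L_nf^{(n)}L_n^\dagger-f^{(n-1)} .
\]
The added terms telescope, so $\Gamma$ changes negligibly. The partial trace of $\tilde h_n$ over site $n$ vanishes. The summands of $\Gamma$ now have different rightmost nontrivial sites, so they are orthogonal and $\|\Gamma_{\pm b_1}\|\lesssim1$.

This construction makes sense for every $|b|\le b_0$ if we use $v=v(u,b)$. Both $L_n$ and $\tilde h_n$ are then uniformly H\"older continuous in $b$ with exponent $1/2$, in operator norm, because $c_k^2$ is uniformly Lipschitz.

{\em Equivalence of the edges.} Let $0<k_0<m$ satisfy $k_0l\equiv1\pmod m$. At $b=b_0$ we have $c_{k_0}=0$, and the auxiliary space splits into blocks of sizes $k_0$ and $m-k_0$. At $b=-b_0$ it splits into the same sizes in the opposite order. Moreover,
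\[
\theta_{k+k_0}(b_0)\equiv\theta_k(-b_0)\pmod\pi .
\]
The cyclic shift by $k_0$ thus identifies the blocks, up to a common sign of the $a_k$ in each block. Such a sign turns $L$ into $-(-1)^kL(-1)^k$. It does not affect the auxiliary trace of a conjugated $\tilde h_n$, which is block diagonal.

Let $\mathsf P_r$ project on strings of length at most $r$ that act trivially on the auxiliary space. Applied to the $n$th summand of $\Gamma$, it gives the normalized auxiliary trace of $(L_{n-r+1}\cdots L_{n-1})\tilde h_n(L_{n-r+1}\cdots L_{n-1})^\dagger$. These traces agree at $\pm b_0$. H\"older continuity gives, for $r=t^4$,
\begin{equation}
\|\mathsf P_r(\Gamma_{b_1}-\Gamma_{-b_1})\|\lesssim r\sqrt{b_0-b_1}\lesssim t^{-3}.
\label{edge}
\end{equation}

{\em Locality of $X_0$.} Conjugate one density of $X$ by $T_0$. The Lax operators to its right cancel. Those on its support produce a sum of $m^2$ auxiliary matrix units with coefficients of norm $O(1)$. At $b=0$ we have $w_k=\pm1$, so
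\[
\ket k\bra{k'}=\pm\,w^{\dagger k}\,w^{m-1}\,w^{\dagger(m-1-k')}
\]
is a product of three contractions.

Since $L(x)^\dagger=\sigma^zL(-x)\sigma^z$, further conjugation to the left obeys \eqref{ric} with $x\to-x$ and $\sigma^\pm\to-\sigma^\pm$. By \eqref{gap}, each conjugated factor is within $\sqrt m\,e^{-ar'/2}$ of its normalized partial trace onto the next $r'$ physical sites. That partial trace is again a contraction. So the conjugated density is within $O(m^{5/2}e^{-ar'/2})$ of a physical operator extending $r'$ sites to the left.

Decompose it according to the number $r'$ of added sites. For fixed $r'>0$, different translates are orthogonal. Here $a\gtrsim\kappa/m^4\ge t^{-3}$, so
\[
\|(1-\mathsf P_r)X_0\|\lesssim m^{5/2}\sum_{r'\ge r-O(t)}e^{-ar'/2}\lesssim t^{-3}.
\]
Together with \eqref{edge} and $\|X_0\|,\|\Gamma_{\pm b_1}\|\lesssim1$, this bounds the boundary term in \eqref{green}.
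\end{proof}

\section{Appendix F: Convergence and saturation of the Mazur bound}

Here we complete the proof of Theorem \ref{t1}.

{\bf Proof of Proposition \ref{p1}.--}
The band estimate is trivial for $t<\Lambda$. Otherwise set $R=\frac12\ln(t/\Lambda)$ and $\mu_\phi=\int\phi\,\d\mu$. Then
\[
\langle X,M_\st\rangle=\mu_\phi,\qquad\|X\|\lesssim\sqrt{\mu_\phi},\qquad\|(\V-1)^\dagger\phi J_0\|\lesssim\sqrt{\mu_\phi}/t .
\]
We transform $M_\st$ in four steps.
\begin{enumerate}
\item At $b=0$, Eq.~\eqref{Z} and $F_1\le1$ give $\|2M_\st-\int_{-R}^R\partial_uB_\st\,\d u\|\lesssim e^{-R}$.

\item Replace $\partial_uB_\st$ by $\partial_\st B$. By \eqref{gauge} and Lemma \ref{l1}(c), the overlap with $X$ changes by $O(\sqrt{\mu_\phi}\,e^R\Lambda\ln^{3/2}m/t)$.

\item Replace $\partial_\st B(u)$ by its average over $|b|\le b_1$. Since $\partial_\st Z$ is holomorphic, only vertical segments at $u=\pm R$ contribute to the change. By Lemma \ref{l1}(a), their norm is at most a constant times
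\[
\frac{e^{-R}}{b_1}\int_0^{b_1}(b_1-b)\sqrt m\,K^{3/2}\,\d b\lesssim e^{-R}.
\]

\item Replace $\partial_\st B$ by $v(u,b_1)\partial_uB$. By Lemma \ref{l2}, the overlap changes by $O(R\Lambda\ln^2t/t)$.
\end{enumerate}
We arrive at twice the conserved vector
\[
Q=\frac1{4b_1}\int_{-R}^R\d u\,v(u,b_1)\int_{-b_1}^{b_1}\d b\;\partial_uB(u+ib).
\]
Conservation gives $\langle X,Q\rangle=\phi(0)\langle M_\st,Q\rangle$. With $\varepsilon=\Lambda\ln^3t/t$, we have shown that
\begin{equation}
\mu_\phi=\phi(0)\langle M_\st,Q\rangle+O\big(\sqrt{\mu_\phi\varepsilon}+\varepsilon\big).
\end{equation}

For $\phi=\phi_1$ we have $\phi(0)=0$, so $\mu_\phi\lesssim\varepsilon$. Since $\phi_1\gtrsim1$ on $1/t\le|\omega|\le2/t$, this is the band estimate.

For $\phi=\phi_0$, let $t\to\infty$. Only the $\sigma^z$ terms of $Q$ overlap with $M_\st$, and $\int_{-b}^b{\rm sech}^2(x_\pm+ib')\,\d b'=\kappa_\pm\sin2b$. Thus
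\begin{equation}
\mu(\{0\})=\int_{\mathbb R}\frac{(\varrho_+-\varrho_-)^2}{\varrho_++\varrho_-}\,\d u,\qquad
\varrho_\pm=\frac{\sin(\pi/m)}{\pi/m}\,\frac1{\cosh(2u\mp\xi)+\cos(\pi/m)} .
\end{equation}
Write the integrand as $\varrho_++\varrho_--4/(\varrho_+^{-1}+\varrho_-^{-1})$, and use
\[
\mathcal I(c):=\int_{\mathbb R}\frac{\d u}{\cosh2u+c}=\frac{\arccos c}{\sqrt{1-c^2}} .
\]
We get
\begin{equation}
\mu(\{0\})=2-\frac{2\,\mathcal I(c/\cosh\xi)}{\cosh\xi\;\mathcal I(c)},\qquad c=\cos\frac\pi m,
\label{ratio}
\end{equation}
which is $D^{(m)}$.\qed

\medskip
{\bf Height of the peaks.--}
The function $1/(\cosh2u+e^h)$ is log-concave in $(u,h)$. Marginals of log-concave functions are log-concave \cite{prekopa}, so $\ln\mathcal I(e^h)$ is concave. It is analytic and not affine, hence strictly concave. The ratio in \eqref{ratio} therefore increases strictly with $c$, and $D^{(m)}>D^{(\infty)}$.

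\medskip
{\bf Saturation.--}
We show that $\Pi J_0$ lies in the closed span of the $Z(z)$ and their adjoints. For real $g\in C_c^\infty(\mathbb R)$, let
\[
Q_b[g]=\frac{-i}{4b}\int g(u)\,[Z(u+ib)-Z(u-ib)]\,\d u+{\rm h.c.}
\]
On each sublattice, Eq.~\eqref{F} gives
\[
\kappa_\pm F_1=1-\tanh\zeta_\pm\tanh\bar\zeta_\pm'-(\tanh\zeta_\pm-\tanh\bar\zeta_\pm')\coth m\Delta .
\]
The off-diagonal strings of $Z$ and $Z^\dagger$ are orthogonal. Their contribution to $\|Q_b[g]\|^2$ thus has as kernel $(4b)^{-2}$ times the double difference of this expression over ${\rm Im}\,z,{\rm Im}\,z'=\pm b$.

The constant drops out, and the second term cancels the contribution of the $\sigma^z$ terms. As $b\to b_0$, the principal values in the third term cancel, because $\coth m\Delta$ has period $i\pi/m$. Its poles at $\Delta=\pm i\pi/m$ leave $(2\pi/m)\,\kappa_\pm\sin2b_0\,\delta(u-u')$. Therefore
\[
\|Q_b[g]\|^2\to\int g^2(\varrho_++\varrho_-),\qquad\langle M_\st,Q_b[g]\rangle\to\int g\,(\varrho_+-\varrho_-).
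\]
Since $\Pi J_0=\Pi M_\st$ has squared norm $D^{(m)}$,
\[
\|\Pi J_0-Q_b[g]\|^2\to\int\big(g-v(u,b_0)\big)^2(\varrho_++\varrho_-),
\]
which can be made arbitrarily small.

Let $\mathcal P$ be spin reversal. Equation \eqref{W} gives $Z(\bar z)^\dagger=-\mathcal PZ(z)\mathcal P$. So $Q_b[g]$ is a combination of the antisymmetric charges $Z-\mathcal PZ\mathcal P$ used in Ref.~\cite{lzp}. Also $\Pi J_0\perp M$. The optimized Mazur bound therefore equals $D^{(m)}$.

\section{Appendix G: Detuned integrals of motion}

In this appendix we prove Theorem \ref{t2}. Let $\eta=\eta_0+\delta$. Constants may now depend on $\eta_0$ and on a fixed $z$ with $|b|<b_0$.

For any $\eta$, Eqs.~\eqref{W} and \eqref{Z} define a formal series $Z^\eta$, with unbounded levels. Each coefficient of $(\V_\eta-1)Z^\eta$ is a finite sum, continuous in $\eta$ and analytic in $z$. It vanishes for rational $\eta/\pi$ and real $z$, hence identically.

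For a neutral string, define the level of a bond as the number of $\sigma^+$ minus the number of $\sigma^-$ to its right. Let $E$ be the sum of the squared levels over all bonds, and $\nu$ the number of non-identity letters. Both act diagonally on strings. Define
\[
Z^{\eta,r}=e^{-E/r}Z^\eta .
\]

\begin{lema}\label{l3}
If $r\to\infty$ and $r\delta^2\to0$, then $\|Z^{\eta,r}-Z^{\eta_0}\|\to0$ and $\|(\V_\eta-1)Z^{\eta,r}\|=O(1/r)$.
\end{lema}

\begin{proof}
{\em Weighted norms.} Fix $|b|<b'<b_0$, and let $\beta\ge0$ satisfy $1-e^{-2\beta}\le\min\kappa_\pm\,(\cos2b-\cos2b')$. Weight each string by $e^{\beta\nu-E/3r}$. As in \eqref{rec}, the squared norms of the weighted $W^p_n$ are obtained by iterating the monotone maps
\begin{equation}
f_p\mapsto e^{-2p^2/3r}\Big\{\cos^2(p\eta)f_p+e^{2\beta}s_p^2\Big[(1-\kappa_n\cos2b)f_p+\kappa_n\frac{f_{p-1}+f_{p+1}}2\Big]\Big\},
\label{iter}
\end{equation}
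with $f_0=1$, starting from $f_p=0$ for $p\ge1$. By the choice of $\beta$, the expression in braces is at most
\[
f_p+e^{2\beta}\kappa_ns_p^2\big[\tfrac12(f_{p-1}+f_{p+1})-\cos2b'\,f_p\big].
\]

For $0<\vartheta\le1$, $k\ge0$ and $0\le i\le m$, take
\[
f_{km+i}=\vartheta^k\,\frac{\sin2b'(m-i)+\vartheta\sin2b'i}{\sin2b'm}.
\]
The last square bracket vanishes unless $m$ divides $p$. If it does, then $s_p^2\le p^2\delta^2$, and the braces are at most $(1+Cp^2\delta^2/\vartheta)f_p$. Thus \eqref{iter} does not increase $f$ once $\vartheta\ge\frac32Cr\delta^2$, and $f$ bounds all iterates. We may let $\vartheta\to0$.

For some $\beta>0$ this gives
\begin{equation}
\|e^{\beta\nu-E/3r}Z^\eta\|=O(1).
\label{mom}
\end{equation}
Taking $\beta=0$ and then $b'\downarrow|b|$, comparison of $f_1$ with \eqref{F} gives $\limsup\|Z^{\eta,r}\|\le\|Z^{\eta_0}\|$. Every coefficient of $Z^{\eta,r}$ converges to that of $Z^{\eta_0}$. Norm convergence follows.

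{\em Almost conservation.} The shift commutes with $E$ and $\nu$. Let $\mathcal G$ be conjugation by $\U_{even}$. Then
\[
(\V_\eta-1)Z^{\eta,r}=[\mathcal G,e^{-E/r}]\,S(Z^\eta).
\]
Group the neutral strings according to which gates carry a non-identity operator, and the charge on each of them. These groups span orthogonal subspaces, invariant under both $\mathcal G$ and $E$.

Consider a group with $k$ such gates, so $k\le\nu$ for each of its strings. Only the levels on the $k$ bonds inside these gates can vary. Each differs by at most $1$ from the fixed level on the next bond, whose modulus is at most $2k$. Hence
\[
E_{\max}-E_{\min}\le9k^2,\qquad E_{\max}\le3E_{\min}+2k .
\]
On this subspace, for large $r$ and for every one of its strings,
\[
\|[\mathcal G,e^{-E/r}]\|\le\frac{9k^2}re^{-E_{\min}/r}\le\frac{C_\beta}r\,e^{\beta\nu-E/3r}.
\]
Now sum over the groups and use \eqref{mom}.
\end{proof}

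{\bf Proof of Theorem \ref{t2}.--}
Choose $r$ with $t/r\to0$ and $r\delta^2\to0$. Let $\mathbb A_t=t^{-1}\sum_{\tau=1}^t\V_{\eta_t}^{2\tau}$, which is a contraction. By Lemma \ref{l3},
\[
\|(\mathbb A_t-1)Z^{\eta_0}\|\le2\|Z^{\eta_t,r}-Z^{\eta_0}\|+O(t/r)\to0,
\]
and the same holds for the adjoints. Let $J$ and $\Pi$ refer to $\eta_0$. Since $\Pi J=2\Pi J_0$ lies in the closed span of these operators (Appendix F), $\mathbb A_t\Pi J\to\Pi J$.

The vector $J=(1+\V_{\eta_0})J_0$ has no component with eigenvalue $-1$. So $J-\Pi J$ is a limit of vectors $(\V_{\eta_0}^2-1)Y$ with $Y$ local. For each such $Y$,
\[
\|\mathbb A_t(\V_{\eta_0}^2-1)Y\|\le\frac{2\|Y\|}t+\|(\V_{\eta_0}^2-\V_{\eta_t}^2)Y\|\to0 .
\]
Thus $\mathbb A_tJ\to\Pi J$. The current depends continuously on $\eta$, so
\[
D_t(\eta_t)=\tfrac14\langle J_{\eta_t},\mathbb A_tJ_{\eta_t}\rangle\to\tfrac14\|\Pi J\|^2=D^{(m)} .\qquad\square
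\]

\end{document}
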